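\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
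\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Sym}{\mathrm{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Irreducible Modules over Linearly Compact Lie Algebras]
{Irreducible Modules over Linearly Compact Lie Algebras and Finite Lie Pseudoalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linearly compact Lie algebras are the formal counterparts of transitive Lie pseudogroups, and they govern the representation theory of finite Lie pseudoalgebras. Their irreducible continuous modules are known in the simple case, by work of Rudakov, Kostrikin, and Bakalov--D'Andrea--Kac. We classify these modules for an \emph{arbitrary} linearly compact Lie algebra, in terms of irreducible modules over finite-dimensional Lie algebras. Each of them is induced from a canonical open subalgebra whose image differs from a sum of Lie--Cartan algebras only by a finite-dimensional part, and the modules over such images are determined completely. In particular, the de Rham, Rumin and Eastwood complexes, together with the split complex of the Poisson algebra, are the only source of irreducible modules that are not induced from finite-dimensional Lie algebras. We obtain Rudakov's irreducibility criterion for every transitive Lie algebra, and a classification of the finite irreducible modules over every finite Lie pseudoalgebra.
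\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the representation theory of linearly compact Lie algebras and of Lie pseudoalgebras that are not assumed to be simple. The base field $\kk$ is algebraically closed and has characteristic $0$.

A topological Lie algebra is \emph{linearly compact} if its underlying space is a product of copies of $\kk$. The basic examples are the Lie algebra $W_n$ of formal vector fields and its closed transitive subalgebras, such as the symmetry algebra of a foliation or of a homogeneous geometric structure. A module is \emph{discrete} if every vector has an open annihilator. By duality, irreducible discrete modules are equivalent to topologically irreducible linearly compact modules.

The infinite-dimensional simple linearly compact Lie algebras form Cartan's four series $W$, $S$, $H$, $K$ \cite{Ca,G2}. Their irreducible discrete modules were studied by Rudakov \cite{Ru1,Ru2} and Kostrikin \cite{Ko}. Apart from finitely many degenerate ones, these modules are induced from the subalgebra of vector fields vanishing at the origin.

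Bakalov, D'Andrea and Kac met the same problem in the theory of \emph{Lie pseudoalgebras} over $H=\UU(\fd)$, where $\fd$ is a finite-dimensional Lie algebra \cite{BDK}. A module over a finite Lie pseudoalgebra is a discrete module over its extended annihilation algebra, which is linearly compact. In \cite{BDK1,BDK2,BDK3} they classified the finite irreducible modules over the primitive simple pseudoalgebras, and realized the degenerate ones in complexes of de Rham, Rumin and Eastwood type. In type $H$ the annihilation algebra is the Poisson algebra $P_{2n}$, a central extension of $H_{2n}$, and a nonzero central charge produces one more complex, which is split exact \cite{BDK3}. D'Andrea \cite{D} treated the non-primitive simple pseudoalgebras. Beyond the simple case, the closest earlier results are \cite{CK}, for $\dim\fd=1$, and the Cartan--Jacobson theorem \cite[Theorem 14.5]{BDK}, which describes the finite pseudoalgebras that have a faithful finite irreducible module.

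Here we solve the problem for every linearly compact Lie algebra $\fg$. We call a Lie algebra \emph{elementary} if a finite sum of closed ideals of types $W,S,H,K,P$ has finite codimension in it. Consider pairs $(\fp,M)$, where $\fp$ is an open subalgebra of $\fg$ and $M$ is a discrete $\fp$-module on which $\fp$ acts through an elementary Lie algebra. Such a pair is \emph{maximal} if this property is lost on inducing $M$ to any larger subalgebra. Our main result, Theorem \ref{tmain}, is the following.
\begin{quote}
\emph{The assignment\/ $(\fp,M)\mapsto\Ind_\fp^\fg M$ is a bijection from the maximal pairs with $M$ irreducible onto the irreducible discrete $\fg$-modules.}
\end{quote}
The irreducible modules over an elementary Lie algebra are classified in Theorem \ref{tcartan}. The two theorems together put every irreducible discrete $\fg$-module in the form
\begin{equation}\label{enormal}
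\Ind_\fh^\fg\,(D_1*\dots*D_l*M_0),\qquad l\ge0 .
\end{equation}
Here $\fh$ is an open subalgebra, $M_0$ is an irreducible module over a finite-dimensional Lie algebra, each $D_i$ is a degenerate module from one of the complexes above, and $*$ is a slightly twisted tensor product (Corollary \ref{cnormal}). We do not classify the modules $M_0$. They cannot be removed from the answer, since finite-dimensional Lie algebras are linearly compact.

The result can also be put in Rudakov's form. A transitive Lie algebra $\fg$ has a largest open subalgebra $\fc$ that is a projective limit of finite-dimensional Lie algebras. We prove that every faithful irreducible discrete module is a quotient of a module induced from an irreducible $\fc$-module, and a submodule of another such module. We also determine exactly when a faithful module induced in this way is irreducible, and we locate its singular vectors (Theorem \ref{trud}).

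For a finite Lie pseudoalgebra $L$, each homomorphism $\rho\colon L\to W(\fd)$ defines a family of tensor modules. Theorem \ref{tpseudo} states that every finite irreducible $L$-module is a quotient of a tensor module for a unique $\rho$. Either it is the tensor module itself, or it is pulled back from the simple pseudoalgebra $\rho(L)$ and appears in \cite{BDK1,BDK2,BDK3,D}.

The proofs proceed by induction along a minimal infinite-dimensional ideal, using Guillemin's structure theory \cite{G1}. There are three difficulties.
\begin{itemize}
\item An abelian ideal need not have an eigenvector in an irreducible module. Hence the stabilizer method of Mackey and Blattner \cite{Bl1}, \cite[Chapter 5]{Di} does not apply.
\item The dual of an abelian ideal may be an arbitrary irreducible discrete module, so it cannot be assumed to have any explicit form.
\item Non-abelian ideals come with central extensions, and the center of an ideal $P_{2n}$ need not act by scalars.
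\end{itemize}
To deal with the first two, we induce from the subalgebra of elements that act locally finitely on the \emph{dual of the ideal}. For finite-dimensional Lie algebras, locally finite elements form a subalgebra by a theorem of Fernando \cite{F} and Kac \cite{K}. In Section \ref{sfk} we adapt its proof by Gabber's theorem \cite{Ga} and obtain a semilinear refinement. The refinement shows that all other directions are transversal to the support of the module, and an argument modeled on Kashiwara's lemma for $D$-modules then applies (Section \ref{sred}). The use of involutivity of characteristic varieties in this subject goes back to Guillemin \cite{G2}. The structure of tensor modules over the five algebras $W,S,H,K,P$ is quoted from the papers above.

\section{Preliminaries on linearly compact Lie algebras}\label{sprel}

This section fixes notation and collects the known results that we use. From now on $\fg$ is a linearly compact Lie algebra, and all modules over linearly compact Lie algebras are discrete.

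\subsection{Discrete modules}
A subspace of $\fg$ is open if and only if it is closed and has finite codimension. Finite sums and continuous images of closed subspaces are closed. If $\fa$ is an open subspace, so is $\{x\in\fa\mid[x,\fg]\subset\fa\}$. The continuous dual $I^*$ of a closed ideal $I$ is a discrete module, and its submodules correspond to the closed ideals of $\fg$ contained in $I$. For these facts see \cite{G1} or \cite[Section 6]{BDK}.

For a module $M$ we write $\ker M=\{x\in\fg\mid xM=0\}$. We write $M^\cA$ for the space of vectors killed by a set of operators $\cA$. The standard filtration of $\UU(\fg)$ is denoted by $\UU_j(\fg)$.

\begin{lemma}\label{lfil}
Let a module $X$ be generated by a finite-dimensional subspace $X_0$, and put $X_j=\UU_j(\fg)X_0$. Then each $X_j$ is finite dimensional, and an element of $\fg$ that preserves $X_0$ preserves every $X_j$. The module $X$ is Noetherian.
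\end{lemma}
\begin{proof}
The first claim holds because $\dim\fg v<\infty$ for all $v$. The second follows from
\begin{equation}\label{ecomm}
x\,y_1\cdots y_jv=y_1\cdots y_j\,xv+\sum_i y_1\cdots[x,y_i]\cdots y_jv .
\end{equation}
If $\fa$ is the annihilator of $X_0$, then $\gr X$ is therefore a finitely generated module over the polynomial ring $\Sym(\fg/\fa)$. This gives the last claim.
\end{proof}

We call $\fg$ \emph{transitive} if some open subspace contains no nonzero ideal. This means that the $\fg$-module $\fg^*$ is finitely generated. By Lemma \ref{lfil}, a transitive Lie algebra satisfies the descending chain condition on closed ideals.

\subsection{Induced modules}
A \emph{pair} $(\fp,M)$ consists of an open subalgebra $\fp$ and a nonzero finitely generated $\fp$-module $M$. The module $\Ind_\fp^\fg M=\UU(\fg)\otimes_{\UU(\fp)}M$ is discrete, and its kernel is the largest ideal of $\fg$ contained in $\ker M$. If this ideal is zero, we say that the pair, or the module $M$, is \emph{effective}. In that case $\fg$ is transitive, since the annihilator of a finite generating set of $M$ contains no nonzero ideal.

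Let $y_1,\dots,y_r$ be a basis of a complement to $\fp$. Then $\Ind_\fp^\fg M=\bigoplus_\alpha y^\alpha\otimes M$ is filtered by the \emph{degree} $|\alpha|$, and every nonzero vector has a \emph{leading term} in $\kk[y_1,\dots,y_r]\otimes M$.

\begin{lemma}\label{llower}
Let $I\subset\fp$ be an ideal of $\fg$, let $M$ be any $\fp$-module, and let $\cA\subset\UU(I)$ be a set that kills $M$. Suppose that for $m_1,\dots,m_r\in M$,
\begin{equation}\label{etrans}
\sum_i\,[a,y_i]\,m_i=0\ \text{ for all } a\in\cA\quad\Longrightarrow\quad m_1=\dots=m_r=0 .
\end{equation}
Then every nonzero $\cA$-stable subspace of $\Ind_\fp^\fg M$ contains a nonzero vector of $M$.
\end{lemma}
\begin{proof}
Let $v$ have degree $d\ge1$ and leading term $\bar v$. All iterated commutators of $a\in\cA$ with the $y_i$ lie in $\UU(I)\subset\UU(\fp)$. Hence $av$ has degree at most $d-1$, and its term of degree $d-1$ is $\sum_i[a,y_i]\,\partial\bar v/\partial y_i$, where $[a,y_i]$ acts on the factor $M$. By \eqref{etrans}, this term is nonzero for some $a$. Now use induction on $d$.
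\end{proof}

\begin{lemma}\label{lsymbol}
Let $\ff$ be a finite-dimensional Lie algebra. Suppose that vectors $w_1,\dots,w_q$ of an $\ff$-module satisfy a family of relations
\[
\sum_i\,(x_{\nu i}+\lambda_{\nu i})\,w_i=0,\qquad x_{\nu i}\in\ff,\quad\lambda_{\nu i}\in\kk,
\]
and that the matrix $(\chi(x_{\nu i}))$ has rank $q$ for every nonzero $\chi\in\ff^*$. Then the $w_i$ generate a finite-dimensional submodule. If $\ff$ is abelian and all $\lambda_{\nu i}$ vanish, then $\ff$ acts nilpotently on this submodule.
\end{lemma}
\begin{proof}
Let $Q$ be the quotient of $\Sym(\ff)^q$ by the rows of $(x_{\nu i})$. It is graded and supported at the origin, so it is finite dimensional and nilpotent. It maps onto the associated graded of $\sum_i\UU(\ff)w_i$. Under the additional assumptions it maps onto $\sum_i\UU(\ff)w_i$ itself.
\end{proof}

\subsection{Lie algebras of Cartan type}\label{ssct}
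By Cartan's theorem, an infinite-dimensional simple linearly compact Lie algebra is one of $W_n$, $S_{n+2}$, $H_{2n}$, $K_{2n+1}$, where $n\ge1$. The only nontrivial perfect central extension of one of them is the Poisson algebra $P_{2n}$, which extends $H_{2n}$ by a center $\kk C$. We say that the algebras of these five series are \emph{of Cartan type}.

Such an algebra has a standard grading $\fs=\prod_{j\ge-2}\fs_j$, and we put $\fs_{\ge m}=\prod_{j\ge m}\fs_j$. The space $\fs_{-2}$ is zero in types $W,S,H$, is one-dimensional in type $K$, and equals $\kk C$ in type $P$. Let $E$ be the derivation that acts on $\fs_j$ as multiplication by $j$. The continuous derivations of $\fs$ are inner in types $W,K$, and form $\ad\fs\oplus\kk E$ in types $S,H,P$. See \cite{G2} and \cite[Section 6]{BDK}.

Put $\fs_-=\fs_{-1}\oplus\fs_{-2}$ in type $K$, and $\fs_-=\fs_{-1}$ in the other types. Then
\begin{equation}\label{esurj}
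[y,\fs_{m+e}]=\fs_m\qquad\text{for }m\ge0\text{ and }0\ne y\in\fs_{-e}\cap\fs_- .
\end{equation}
Indeed, in type $W$ the operator $\ad y$ is a partial derivative. The same is true on Hamiltonians in types $H,P$, and on the $(n-2)$-forms whose differentials are the divergence-free fields in type $S_n$. In type $K$, it acts on generating functions as a homogeneous locally nilpotent derivation sending some coordinate to $1$. All these operators are surjective.

For a finite-dimensional irreducible $\fs_0$-module $U$, let $\cV(U)$ be the \emph{tensor module} induced from $U$, with $\fs_{\ge1}$ acting on $U$ by zero. In type $P$ we also let $C$ act as $1$. We need the following consequences of the explicit description of these modules.

\begin{theorem}[\cite{Ru1,Ru2,Ko,BDK1,BDK2,BDK3}]\label{tknown}
Each $\cV(U)$ has a finite composition series. Every nontrivial composition factor $D$ embeds in some $\cV(U')$, and $D^{\fs_{\ge1}}$ is finite dimensional. In types $S,H$ the series and the embeddings can be chosen compatible with the gradings, up to shift.

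The module $\cV(U)$ is reducible for only finitely many $U$. Each of these is dual to the fiber of a term of the de Rham complex in types $W,S$, of the Rumin complex in type $K$, or of the Eastwood complex in types $H,P$.
\end{theorem}

In particular $\End_\fs D=\kk$. A nontrivial composition factor that is not isomorphic to a tensor module will be called \emph{degenerate}.

\subsection{Ideals}
A \emph{Cartan ideal} of $\fg$ is a closed ideal isomorphic to a Lie algebra of Cartan type. The algebra $\fg$ is \emph{elementary} if some finite sum of Cartan ideals has finite codimension. The empty sum is allowed, so finite-dimensional Lie algebras are elementary.

A Cartan ideal $\fs$ is perfect, and its proper closed ideals are central. Hence a closed ideal of $\fg$ either contains $\fs$ or commutes with it. In particular, distinct Cartan ideals commute.

\begin{lemma}\label{lelem}
An elementary Lie algebra $\ft$ has finitely many Cartan ideals. If $J$ is a closed ideal of a closed ideal $I$ of $\ft$, and $J$ contains no Cartan ideal of $\ft$, then $\dim J<\infty$.
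\end{lemma}
\begin{proof}
Let $\fs^1+\dots+\fs^k$ have finite codimension. Its centralizer meets it in the sum of the centers, so the centralizer is finite dimensional. Thus there are no other Cartan ideals. If $\fs^i\not\subset I$, then $\fs^i$ commutes with $I$. If $\fs^i\subset I$, then it is a Cartan ideal of $I$, and it commutes with $J$. Hence $J$ lies in the centralizer.
\end{proof}

The Cartan--Guillemin theorem \cite{G1,Bl2} states that a non-abelian minimal closed ideal of a transitive Lie algebra is isomorphic to $\fs[[t]]=\fs[[t_1,\dots,t_q]]$, where $q\ge0$ and $\fs$ is simple, possibly finite dimensional. Every continuous derivation of $\fs[[t]]$ is the sum of a vector field from $W_q$ and an element of $(\Der\fs)[[t]]$; see \cite[Section 6]{BDK}.

\begin{lemma}\label{lideal}
Let $\fg$ be transitive and not elementary. Then there is an ideal $I$, minimal among the infinite-dimensional closed ideals, of one of the following two kinds.
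\begin{itemize}
\item[(A)] $I$ is abelian.
\item[(B)] $[I,I]$ is dense in $I$, the center $Z$ of $I$ is finite dimensional, and $I/Z\simeq\fs[[t_1,\dots,t_q]]$ with $\fs$ simple and $q\ge1$.
\end{itemize}
\end{lemma}
\begin{proof}
Every infinite-dimensional closed ideal contains a minimal one. Let $I$ be minimal. A finite-dimensional ideal $F\subset I$ of $\fg$ is central in $I$, because its centralizer in $I$ is a closed ideal of finite codimension in $I$.

Suppose that $[I,I]$ is finite dimensional, and choose an open subspace $\fa$ with $\fa\cap[I,I]=0$. The center of $I$ is $\{x\in I\mid[x,I]\subset\fa\}$, which is open in $I$. Hence $I$ is abelian. Otherwise $[I,I]$ is dense, $Z$ is finite dimensional, and $I/Z$ is a minimal closed ideal of $\fg/Z$. By the Cartan--Guillemin theorem, $I$ is then of kind (B) or is a Cartan ideal.

Suppose that all minimal $I$ are Cartan ideals. They commute, so the descending chain condition for their centralizers shows that they are finite in number, say $\fs^1,\dots,\fs^k$. Their common centralizer contains none of them, and so is finite dimensional. Inner derivations have finite codimension in each $\Der\fs^i$. Hence $\sum\fs^i$ has finite codimension in $\fg$, contrary to the assumption.
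\end{proof}

\section{Locally finite elements}\label{sfk}

In this section we construct the subalgebras from which modules will be induced.

\subsection{A semilinear Fernando--Kac theorem}
We use Gabber's theorem in the following form \cite[Theorem II]{Ga}. Let $B$ be a flat $\kk[\ep]/(\ep^2)$-algebra such that $B/\ep B$ is commutative and Noetherian. Let $Y$ be a finitely generated $B$-module that is flat over $\kk[\ep]/(\ep^2)$. Then the radical of the annihilator of $Y/\ep Y$ in $B/\ep B$ is closed under the bracket $\ep^{-1}[\,\cdot\,,\cdot\,]$.

\begin{proposition}\label{pfk}
Let $X$ be a finitely generated $\fg$-module, and let $\fg[X]$ be the set of elements of $\fg$ that act locally finitely on $X$.
\begin{itemize}
\item[(i)] $\fg[X]$ is an open subalgebra, and $X$ is a union of finite-dimensional $\fg[X]$-submodules.
\item[(ii)] Let $\KK\supset\kk$ be a field, $\theta$ a $\kk$-linear derivation of $\KK$, and $y\in\KK\otimes\fg$. If $\KK\otimes X$ is a union of finite-dimensional $\KK$-subspaces stable under $y-\theta$, then $y\in\KK\otimes\fg[X]$.
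\end{itemize}
\end{proposition}
\begin{proof}
Let $X_0$ be a finite-dimensional generating subspace, with annihilator $\fa$. Consider the subalgebras $\fn\supset\fa$ such that $y\in\KK\otimes\fn$ for all $\KK,\theta,y$ as in (ii). The algebra $\fg$ is one of them. Choose one, $\fn$, with $\dim\fn/\fa$ minimal. Put $X'=\UU(\fn)X_0$, with the filtration $X'_j=\UU_j(\fn)X_0$. Let $\fn'$ be the set of elements of $\fn$ that act nilpotently on the $\Sym(\fn)$-module $\gr X'$. It is a subspace containing $\fa$.

We claim that $\fn'$ is a subalgebra. Put $\fa'=\{x\in\fa\mid[x,\fn]\subset\fa\}$, so that $\fa'X'_j\subset X'_{j-1}$ by \eqref{ecomm}. Choose a complement $F$ to $\fa'$ in $\fn$. For $u,v\in F$, let $\{u,v\}$ be the component of $[u,v]$ in $F$, and extend this bracket to a biderivation of $\Sym(F)$. The product $fg+\frac{\ep}{2}\{f,g\}$ makes $B=\Sym(F)[\ep]/(\ep^2)$ an associative algebra; the Jacobi identity is not needed for this. The algebra $B$ is generated over $\kk[\ep]/(\ep^2)$ by $F$, with defining relations $uv-vu=\ep\{u,v\}$.

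Let $Y=\bigoplus_jX'_j/X'_{j-2}$. Each $x\in\fn$ induces an operator $\hat x$ of degree $1$ on $Y$, and the inclusions $X'_j\subset X'_{j+1}$ induce an operator $\ep$ of degree $1$. We have $[\hat x,\hat y]=\ep\,\widehat{[x,y]}$, and $\hat x=0$ for $x\in\fa'$. So $Y$ is a finitely generated $B$-module. The kernel of $\ep$ equals its image, and $Y/\ep Y=\gr X'$. By Gabber's theorem, $F\cap\fn'$ is closed under $\{\,,\}$. Since $[\fa',\fn]\subset\fa\subset\fn'$, the claim follows.

Now let $\KK,\theta,y$ be as in (ii), so that $y\in\KK\otimes\fn$. The derivation $\theta$ preserves each $\KK\otimes X'_j$. Hence $y-\theta$ induces multiplication by $y$ on $\KK\otimes\gr X'$. For $v\in\KK\otimes X'$, all vectors $(y-\theta)^iv$ lie in a single term of the filtration. Therefore $y$ acts nilpotently on $\KK\otimes\gr X'$. In characteristic $0$, radicals commute with extension of scalars, so $y\in\KK\otimes\fn'$.

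By minimality $\fn'=\fn$, and thus $X'$ is finite dimensional. By Lemma \ref{lfil}, $X$ is the union of the finite-dimensional $\fn$-modules $\UU_j(\fg)X'$. So $\fn\subset\fg[X]$. The opposite inclusion is the case $\KK=\kk$, $\theta=0$ of the defining property of $\fn$.
\end{proof}

\subsection{The compact subalgebra}

\begin{definition}
The \emph{compact subalgebra} of a transitive Lie algebra $\fg$ is $\fc=\fc(\fg)=\fg[\fg^*]$.
\end{definition}

By Proposition \ref{pfk}, the $\fc$-stable open subspaces form a basis of neighborhoods of $0$ in $\fg$. Thus $\fc$ is the largest open subalgebra that is a projective limit of finite-dimensional Lie algebras. Every irreducible $\fc$-module factors through a finite-dimensional quotient of $\fc$.

\begin{lemma}\label{lcompact}
Let $(\fn,M)$ be an effective pair with $\fn\supset\fc$. Then $\ker M\subset\fc$, and $\fc/\ker M$ is the compact subalgebra of $\fn/\ker M$.
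\end{lemma}
\begin{proof}
Let $\fc'\subset\fn$ be the preimage of $\fc(\fn/\ker M)$. The $\fn$-module $(\fn/\ker M)^*$ is a subquotient of $\fg^*$, so $\fc\subset\fc'$. Conversely, the annihilator of a finite generating set of $M$ contains a $\fc'$-stable open subspace $\fa$, and $\fa$ contains no nonzero ideal of $\fg$. So the finite-dimensional $\fc'$-stable space $\fa^\perp$ generates $\fg^*$. By Lemma \ref{lfil}, $\fc'\subset\fc$.
\end{proof}

\section{Ideals of Cartan type}\label{scartan}

Throughout this section, $\ft$ is a linearly compact Lie algebra and $\fs$ is a Cartan ideal of $\ft$. We describe the irreducible $\ft$-modules in terms of Lie algebras from which this ideal has been removed.

\subsection{Singular vectors}
Let $\ft'$ be the centralizer of $\fs$ in types $W,K$. In the other types, let $\ft'$ be the set of elements that act on $\fs$ by a multiple of $E$. Then $\ft=\fs+\ft'$, and $\fs\cap\ft'$ is the center of $\fs$. There is a character $\kappa$ of $\ft/\fs$ such that $y\in\ft'$ acts on $\fs$ as $\kappa(y)E$. We put
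\begin{equation}\label{en}
\fn=\ft'+\fs_{\ge0},\qquad\text{so that}\qquad\ft=\fn\oplus\fs_- .
\end{equation}
A module over $\ft$, $\fn$ or $\fs$ is \emph{of tensor type} if it contains a nonzero finite-dimensional $\fs_0$-submodule killed by $\fs_{\ge1}$.

\begin{lemma}\label{lsing}
Let $R$ be an $\fn$-module killed by $\fs_{\ge m+1}$, where $m\ge0$. If $m\ge1$, assume that $R^{\fs_m}=0$. If $m=0$, assume that $R$ is not of tensor type. Then $(\Ind_\fn^\ft R)^{\fs_{\ge m+1}}=R$, and every nonzero $\fn$-submodule of $\Ind_\fn^\ft R$ contains a nonzero vector of $R$.
\end{lemma}
\begin{proof}
Give $\fs_{-e}$ the weight $e$, and filter $\Ind_\fn^\ft R$ by the weight of ordered monomials in $\fs_-$. The associated graded space is $B\otimes R$, where $B=\UU(\fs_-)$ in type $K$ and $B=\Sym(\fs_-)$ otherwise.

Let $x\in\fs_{m+l}$ with $l\ge1$, and move $x$ to the right through a monomial of weight $d$. In each resulting term, $x$ has been bracketed with factors of some total weight $e$, which gives an element of $\fs_{m+l-e}$. The term is zero if $e<l$. It has weight at most $d-e$ if $l\le e\le m+l$, and at most $d-m-l$ if $e>m+l$. So $x$ induces a map $B_d\otimes R\to B_{d-l}\otimes R$. This map is a matrix with entries in $\fs_m$ if $m\ge1$, and in $\fs_m+\kk$ if $m=0$. Its $\fs_m$-part $\sigma(x)$ comes from the terms with $e=l$.

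Fix a nonzero $\chi\in\fs_m^*$. For $x\in\fs_{m+1}$, the operator $\chi(\sigma(x))$ is the derivation of $B$ that sends $y\in\fs_{-1}$ to $\chi([x,y])$ and kills $\fs_{-2}$. By \eqref{esurj}, every linear form on $\fs_{-1}$ arises in this way. The common kernel of these derivations is $\kk$, except in type $K$, where it is $\kk[w]$ with $0\ne w\in\fs_{-2}$. In type $K$ we have in addition
\[
\chi(\sigma(x))\,w^j=j\,\chi([x,w])\,w^{j-1},\qquad x\in\fs_{m+2},
\]
and $\chi([x,w])\ne0$ for some $x$ by \eqref{esurj}. Hence in all types the operators $\chi(\sigma(x))$ have no common kernel on $B_d$ for $d\ge1$.

Suppose that a vector of weight $d\ge1$ is killed by $\fs_{\ge m+1}$. Apply Lemma \ref{lsymbol}, with $\ff=\fs_{\ge m}/\fs_{\ge m+1}$, to the coefficients of its leading term. They generate a nonzero finite-dimensional $\ff$-submodule of $R$, which is nilpotent if $m\ge1$. This contradicts the assumptions, and proves the first claim. The second follows, since in an $\fn$-submodule a nonzero vector of least weight is killed by $\fs_{\ge m+1}$.
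\end{proof}

\subsection{Twisted tensor products}
Let $D$ be a tensor module over $\fs$ or one of its composition factors, and let $M'$ be a $\ft'$-module. We define a $\ft$-module $D*M'$.

In types $W,S,H,K$ we put $D*M'=D\otimes M'$. An element $x\in\fs$ acts as $x\otimes1$, and $y\in\ft'$ acts as $\kappa(y)E\otimes1+1\otimes y$. Here $E$ is the degree operator for a grading of $D$, which is fixed once for each $D$. Shifting the grading amounts to twisting $M'$ by a multiple of $\kappa$.

In type $P$ we have $[y,C]=-2\kappa(y)C$ for $y\in\ft$, so $C$ need not be central. On an irreducible module over $\ft$, $\fn$ or $\ft'$ it is either zero or bijective. If it is zero, we may pass to $\ft/\kk C$ and to type $H$. We therefore consider only modules $M$ on which $C$ is bijective. Adjoin a square root $\gamma$ of $C$, and set
\[
\widetilde M=\kk[\gamma^{\pm1}]\otimes_{\kk[C^{\pm1}]}M=M\oplus\gamma M,\qquad
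y(\gamma^i\otimes v)=\gamma^i\otimes\bigl(y-i\kappa(y)\bigr)v .
\]
We regard $M$ as the even part of $\widetilde M$, and $\gamma M$ as the odd part. The space $D\otimes\widetilde{M'}$ is a $\ft$-module on which $x\in\fs_j$ acts as $x\otimes\gamma^{-j}$ and $y\in\ft'$ acts as $1\otimes y$. The two definitions agree on $C\in\fs_{-2}$, and the commutation relations hold because $[y,\gamma^{-j}]=j\kappa(y)\gamma^{-j}$.

The algebra $\fs_0=\mathfrak{sp}_{2n}$ acts locally finitely on $D$. So $-1\in\mathrm{Sp}_{2n}$ defines a parity decomposition $D=D^0\oplus D^1$, and $\fs_j$ changes parity by $j$. We take the even part:
\[
D*M'=(D^0\otimes M')\oplus(D^1\otimes\gamma M').
\]

\subsection{Irreducible modules}
For $\ft=\fs$ of type $W$, $S$ or $H$, part (i) of the next theorem is due to Rudakov \cite{Ru1,Ru2}. In parts (ii) and (iii), $C$ is assumed to act bijectively in type $P$.

\begin{theorem}\label{tcartan}
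\begin{itemize}
\item[(i)] The functor $\Ind_\fn^\ft$ gives a bijection from the irreducible $\fn$-modules that are not of tensor type onto the irreducible $\ft$-modules that are not of tensor type.
\item[(ii)] The irreducible $\ft$-modules of tensor type are the modules $D*M'$, where $D$ is a composition factor of a tensor module and $M'$ is an irreducible $\ft'$-module. Both $D$ and $M'$ are unique up to isomorphism.
\item[(iii)] The irreducible $\fn$-modules of tensor type are the subspaces $U*M'$ of $\cV(U)*M'$ with $M'$ irreducible, and $\Ind_\fn^\ft(U*M')=\cV(U)*M'$. This module is irreducible if and only if $\cV(U)$ is.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $R$ be irreducible and not of tensor type. Take the least $m\ge0$ with $R^{\fs_{\ge m+1}}\ne0$. This space is a submodule, so it equals $R$, and Lemma \ref{lsing} applies. It shows that $\Ind_\fn^\ft R$ is irreducible, is not of tensor type, and has $R$ as its only irreducible $\fn$-submodule.

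Conversely, let $M$ be an irreducible $\ft$-module that is not of tensor type. Take the least $m\ge0$ such that $R=M^{\fs_{\ge m+1}}$ is nonzero. By Lemma \ref{lsing}, the surjection $\Ind_\fn^\ft R\to M$ is injective. Then $R$ is irreducible, since induction is exact and faithful.

(ii) We use the following standard fact. If $D$ is irreducible and $\End_\fs D=\kk$, then the evaluation map $D\otimes\Hom_\fs(D,M)\to M$ is injective, and every $\fs$-submodule of $D\otimes F$, for a vector space $F$, has the form $D\otimes F'$.

Suppose first that the type is not $P$. For a $\ft$-module $M$, the space $M'=\Hom_\fs(D,M)$ is a $\ft'$-module under $y\cdot\varphi=y\varphi-\kappa(y)\varphi E$. Evaluation embeds $D*M'$ in $M$, which also shows that $M'$ is discrete. For $M=D*M''$ we recover $M'=M''$, and the submodules of $D*M'$ correspond to those of $M'$. If $M$ is of tensor type, it receives a nonzero map from some $\cV(U)$. By Theorem \ref{tknown} it then contains a composition factor $D$ of $\cV(U)$. Hence $M=D*M'$ if $M$ is irreducible.

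In type $P$, define a new action of $\fs$ on $\widetilde M$ by letting $x\in\fs_j$ act as $\gamma^jx$. For this action $C$ is the identity, and $\fs$ commutes with $\gamma$ and with $\ft'$. The space $\Hom_\fs(D,\widetilde M)$, taken for the new action, has a parity decomposition. The algebra $\ft'$ acts on it by even operators and $\gamma$ by an odd bijection. So it equals $\widetilde{M'}$, where $M'$ is its even part. The even part of the evaluation map is an embedding of $\ft$-modules $D*M'\to M$.

For $M=D*M''$ we have $\widetilde M=D\otimes\widetilde{M''}$, with the new action on the first factor only. Hence $M$ determines $D$ and $M''$, and its submodules correspond to those of $M''$. If $M$ is of tensor type, then so is $\widetilde M$ for the new action, and we conclude as before.

(iii) An irreducible $\fn$-module of tensor type is killed by the ideal $\fs_{\ge1}$, and $\fn/\fs_{\ge1}=\fs_0\oplus\ft'$. So it is the outer tensor product of some $U$ with an irreducible $\ft'$-module. After a twist of the second factor by a multiple of $\kappa$, it becomes $U*M'$. The natural map from the induced module to $\cV(U)*M'$ sends $y^\alpha\otimes(u\otimes v)$ to $y^\alpha u\otimes v$, or to $y^\alpha u\otimes\gamma^{|\alpha|}v$ in type $P$. Thus it is bijective. The last claim follows from (ii), applied to a composition series of $\cV(U)$ as in Theorem \ref{tknown}.
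\end{proof}

If $\ft$ is elementary, then $\ft'$ and $\fn/\fs_{\ge m+1}$ are elementary and have one Cartan ideal fewer. Repeated use of Theorem \ref{tcartan} therefore classifies the irreducible modules over an elementary Lie algebra in terms of those over finite-dimensional Lie algebras.

\begin{lemma}\label{lcelem}
Let $\ft$ be elementary, with Cartan ideals $\fs^1,\dots,\fs^k$, and let $\fn_i$ be the subalgebra \eqref{en} for $\fs^i$. Then $\ft$ is transitive, $\fc(\ft)=\bigcap_i\fn_i$, and $\ft=\fc(\ft)\oplus\fs^1_-\oplus\dots\oplus\fs^k_-$.
\end{lemma}
\begin{proof}
The subspaces $\bigoplus_i\fs^i_{\ge m}$, $m\ge1$, form a basis of neighborhoods of $0$ and contain no nonzero ideal. They are stable under $\bigcap\fn_i$, so $\bigcap\fn_i\subset\fc(\ft)$. If $y\notin\fn_i$, then \eqref{esurj} gives
\[
\fs^i_{\ge m}\subset[y,\fs^i_{\ge m+1}]+\fs^i_{\ge m+1},\qquad m\ge0 .
\]
So every $y$-stable open subspace contains $\fs^i_{\ge0}$, and $y\notin\fc(\ft)$. The decomposition of $\ft$ follows from \eqref{en}, because $\fs^i\subset\fn_j$ for $i\ne j$.
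\end{proof}

\section{Abelian ideals and current ideals}\label{sred}

In this section $\fg$ is transitive and not elementary, $\fc$ is its compact subalgebra, and $I$ is an ideal as in Lemma \ref{lideal}. Let $\fn\supset\fc$ be a subalgebra. We call a nonzero $\fn$-module $M$ \emph{essential} if every nonzero $\fc$-submodule of $\Ind_\fn^\fg M$ contains a nonzero vector of $M$. Our goal is the following statement.

\begin{proposition}\label{pred}
There is a proper subalgebra $\fn\supset\fc$ of $\fg$ with these properties.
\begin{itemize}
\item[(i)] If $(\fp,M)$ is an effective pair and $\fp/\ker M$ is elementary, then $\fp\subset\fn$.
\item[(ii)] An effective $\fn$-module is essential if it is irreducible or is induced from an irreducible $\fc$-module.
\item[(iii)] Every faithful irreducible $\fg$-module contains an essential $\fn$-submodule.
\end{itemize}
\end{proposition}

For both kinds of ideal we will have $I\subset\fn$, and we will use the next lemma. As before, $y_1,\dots,y_r$ is a basis of a complement to $\fn$ in $\fg$.

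\begin{lemma}\label{lhomog}
Let the $\fn$-module $M$ be irreducible, or induced from an irreducible $\fc$-module $R$. Let $\cA$ be either $I$ or an $\ad\fn$-stable subspace of $\UU(\fc)$. Then $M^\cA$ is $0$ or $M$.
\end{lemma}
\begin{proof}
The space $M^\cA$ is a submodule, so we may assume $M=\Ind_\fc^\fn R$. An element of $\fn\setminus\fc$ acts injectively on $M$. This settles the case $\cA=I\not\subset\fc$. If $\cA\subset\UU(\fc)$, then the coefficients of the leading term of a vector of $M^\cA$ lie in $R^\cA$. So $M^\cA\ne0$ implies $R^\cA=R$, and then $M^\cA=M$.
\end{proof}

\subsection{Ideals of kind (A)}
Let $I$ be abelian. The module $X=I^*$ is finitely generated and infinite dimensional. By minimality of $I$, each of its nonzero submodules has finite codimension. We take
\[
\fn=\fg[X].
\]
By Proposition \ref{pfk}(i), $\fn$ is a proper open subalgebra. It contains $\fc$, because $X$ is a quotient of $\fg^*$. Also $I\subset\fc$, because $(\ad x)^2=0$ for $x\in I$.

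Call an ideal of $\Sym(I)=\UU(I)$ \emph{admissible} if it is $\fn$-stable and contains an open subspace of $I$. Since $X$ is a union of finite-dimensional $\fn$-modules, every vector of an $\fn$-module is killed by an admissible ideal.

\begin{lemma}\label{label}
Let $M$ be an $\fn$-module with $IM\ne0$, killed by an admissible ideal $\fq$. Suppose that $M^\fr=0$ for every admissible ideal $\fr\supsetneq\fq$. Then $M$ is essential.
\end{lemma}
\begin{proof}
The algebra $A=\Sym(I)/\fq$ is finitely generated. Its minimal primes are stable under derivations \cite[3.3.3]{Di}, and some product of them is zero. So one of them kills a nonzero vector of $M$, and it must be zero. Thus $A$ is a domain. Let $\KK$ be its field of fractions. The natural map $I\to A$ is a nonzero element $z\in A\otimes X$, the generic point of the support of $M$.

\emph{Step 1: the submodule $Y=\UU(\KK\otimes\fg)z$ has finite codimension in $\KK\otimes X$.}
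Let $Q=(A\otimes X)/A\,\UU(\fg)z$, with the filtration coming from Lemma \ref{lfil}. Then $\gr Q$ is a finitely generated graded module over a polynomial ring over $A$. By generic freeness \cite[Theorem 14.4]{E}, it becomes free over $A$ after a nonzero element $a\in A$ is inverted. Then $Q[a^{-1}]$ is free too. Choose a $\kk$-point of $A[a^{-1}]$ at which $z$ takes a value $z_0\ne0$. The fiber of $Q$ at this point is $X/\UU(\fg)z_0$, which is finite dimensional. Hence so is $\KK\otimes_AQ$.

\emph{Step 2: the matrix $([f,y_i])$, with $f\in\fq$ and $1\le i\le r$, has rank $r$ over $\KK$.}
Suppose that $\sum_ia_i[f,y_i]=0$ in $\KK$ for all $f\in\fq$, where $a_i\in\KK$. Put $y=\sum_ia_i\otimes y_i$. The map $f\mapsto\sum_ia_i[f,y_i]$ is a derivation $\Sym(I)\to\KK$ that kills $\fq$, so it defines a derivation $\theta$ of $\KK$. For $x\in I$,
\[
\langle\theta z,x\rangle=\langle z,[x,y]\rangle=\langle yz,x\rangle .
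\]
Thus $T=y-\theta$ kills $z$. Commutation with $T$ preserves $\KK\otimes\fg$ and $\KK$. Hence $T$ preserves the finite-dimensional spaces $Y_j=\UU_j(\KK\otimes\fg)z$. Given $v\in\KK\otimes X$, Step 1 provides $d$ and $j$ such that
\[
T^dv\in Y_j+\sum_{i<d}\KK\,T^iv .
\]
The right-hand side is finite dimensional, is $T$-stable, and contains $v$. By Proposition \ref{pfk}(ii), $y\in\KK\otimes\fn$. So all $a_i$ are zero.

\emph{Step 3.}
Let $\fr$ be the ideal generated by $\fq$ and the $r\times r$ minors of this matrix. Modulo $\fq$, the map $(f,y)\mapsto[f,y]$ is an $\fn$-equivariant pairing of $\fq$ with $\fg/\fn$. By the Leibniz rule, $\fr$ is therefore $\fn$-stable. It is larger than $\fq$ by Step 2, so $M^\fr=0$. If $\sum_i[f,y_i]m_i=0$ for all $f\in\fq$, then $\fr$ kills each $m_i$ by Cramer's rule. Thus \eqref{etrans} holds for $\cA=\fq\subset\UU(\fc)$, and Lemma \ref{llower} applies.
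\end{proof}

\begin{proof}[Proof of Proposition \ref{pred} for kind \textup{(A)}]
(i) The image of $I\cap\fp$ in $\fp/\ker M$ is a closed abelian ideal, so it is finite dimensional by Lemma \ref{lelem}. Hence $I\cap\ker M$ is open in $I$. It is $\fp$-stable and contains no nonzero ideal of $\fg$. Its annihilator in $X$ is thus a finite-dimensional $\fp$-stable generating subspace. By Lemma \ref{lfil}, $\fp\subset\fn$.

(ii) We have $IM\ne0$ because $M$ is effective. By Lemma \ref{lhomog}, the annihilator of $M$ in $\Sym(I)$ is admissible and satisfies the hypothesis of Lemma \ref{label}.

(iii) Let $V$ be faithful and irreducible, so that $V^I=0$. Admissible ideals satisfy the ascending chain condition. Choose one, $\fq$, maximal subject to $V^\fq\ne0$, and apply Lemma \ref{label} to $M=V^\fq$.
\end{proof}

\subsection{Ideals of kind (B)}
Now let $I/Z\simeq\fs[[t]]$ with at least one variable. Let $I_k\subset I$ be the preimage of the space of series of order at least $k$. Each $y\in\fg$ acts on $\fs[[t]]$ by a derivation. So $[y,I_{k+1}]\subset I_k$, and $y$ induces on
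\[
G=\bigoplus_kI_k/I_{k+1}=\kk[t]\otimes\fs
\]
a derivative $\partial_y$ with constant coefficients. We take
\[
\fn=\{y\in\fg\mid\partial_y=0\}.
\]
This is the normalizer of $I_1$. It is an open subalgebra that contains $I$ and preserves every $I_k$. It is proper, because $I_1$ is infinite dimensional and $I$ is minimal.

Each $I_k$ contains the center $Z$, so we use a finer filtration. For $k\ge0$, let $J_k$ be the closure of $\sum_{i+j=k}[I_i,I_j]$. Then $I=J_0\supset J_1\supset\cdots$, and
\[
J_k\subset I_k,\qquad[J_k,J_l]\subset J_{k+l},\qquad[\fn,J_k]\subset J_k,\qquad[\fg,J_{k+1}]\subset J_k .
\]

\begin{lemma}\label{lJ}
\begin{itemize}
\item[(i)] Every open subspace of $I$ contains some $J_k$.
\item[(ii)] If $y\notin\fn$, then $[y,J_{k+1}]+J_{k+1}=J_k$ for all $k\ge0$. Hence a $y$-stable subspace of $\fg$ that contains some $J_k$ contains $I$.
\item[(iii)] We have $J_1\subset\fc\subset\fn$.
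\end{itemize}
\end{lemma}
\begin{proof}
(i) If $\fa\subset I$ is open, then $\{x\in I\mid[x,I]\subset\fa\}$ is open and contains $Z$. So it contains some $I_i$, and then $J_{2i}\subset\fa$.

(ii) The bracket induces a map $G\otimes G\to\bigoplus_kJ_k/J_{k+1}$ with dense image in each degree. It intertwines $\partial_y\otimes1+1\otimes\partial_y$ with the operator of degree $-1$ induced by $y$. The former is a nonzero derivative with constant coefficients on $\kk[t,t']\otimes\fs\otimes\fs$, so it is surjective. The claim follows, since $[y,J_{k+1}]+J_{k+1}$ is closed.

(iii) For $x\in J_1$ we have $(\ad x)^{k+1}\fg\subset J_k$. By (i), $x$ is locally nilpotent on $\fg^*$. An element of $\fc$ preserves a proper open subspace of $I$, so it lies in $\fn$ by (i) and (ii).
\end{proof}

\begin{lemma}\label{lcur}
Let $M$ be a nonzero $\fn$-module such that $J_{k+1}M=0$ and $M^{J_k}=0$ for some $k\ge0$. Then $M$ is essential.
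\end{lemma}
\begin{proof}
It suffices to check \eqref{etrans} for $\cA=J_{k+1}\subset\fc$. Suppose that $\sum_i[x,y_i]m_i=0$ for all $x\in J_{k+1}$.

If $k\ge1$, then $J_k/J_{k+1}$ is abelian. It acts on the submodule generated by the $m_i$ through a finite-dimensional quotient $\ff$. Lemma \ref{lJ}(ii) is the rank condition of Lemma \ref{lsymbol}, so this action is nilpotent. As $M^{J_k}=0$, all $m_i$ vanish.

Let $k=0$. The derivatives $\partial_{y_i}$ are linearly independent. So for $a\in I$ and $1\le j\le r$ there is $a_j\in I_1$ with $[a_j,y_i]\equiv\delta_{ij}a$ modulo $I_1$. For $b\in I$, the element $x=[a_j,b]$ lies in $J_1$, and $[x,y_i]\equiv\delta_{ij}[a,b]$ modulo $J_1$. Hence $[I,I]$ kills $m_j$. Since $[I,I]$ is dense in $I=J_0$, we get $m_j=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pred} for kind \textup{(B)}]
(i) By Lemma \ref{lJ}(i), $J_l\subset\fp$ for some $l\ge1$. Then $J_l$ is an ideal of the ideal $I\cap\fp$ of $\fp$. Its lower central series tends to $0$, so its image in $\fp/\ker M$ contains no Cartan ideal. By Lemma \ref{lelem} this image is finite dimensional, and therefore $\ker M$ contains some $J_k$. But $\ker M$ is $\fp$-stable and does not contain $I$. By Lemma \ref{lJ}(ii), $\fp\subset\fn$.

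(ii) Take the least $k\ge0$ with $M^{J_{k+1}}\ne0$. By Lemma \ref{lhomog} we have $J_{k+1}M=0$, and also $M^I=0$ because $M$ is effective. So Lemma \ref{lcur} applies.

(iii) Let $V$ be faithful and irreducible, so that $V^I=0$. Take the least $k\ge0$ with $V^{J_{k+1}}\ne0$, and apply Lemma \ref{lcur} to this space.
\end{proof}

\subsection{The reduction step}

\begin{corollary}\label{cred}
Let $\fn$ be as in Proposition \ref{pred}. Then $\Ind_\fn^\fg$ is a bijection from the effective irreducible $\fn$-modules onto the faithful irreducible $\fg$-modules.
\end{corollary}
\begin{proof}
An effective irreducible $M$ is essential, so it lies in every nonzero $\fn$-submodule of $\Ind_\fn^\fg M$. Hence the induced module is irreducible and determines $M$. Conversely, let $M$ be an essential $\fn$-submodule of a faithful irreducible module $V$. The kernel of the surjection $\Ind_\fn^\fg M\to V$ meets $M$ in zero, so it is zero. It follows that $M$ is irreducible and effective.
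\end{proof}

\section{Classification of irreducible discrete modules}\label{sclass}

\subsection{The main theorem}
Let $\fg$ be any linearly compact Lie algebra. A pair $(\fp,M)$ is \emph{elementary} if $\fp/\ker M$ is elementary. The pairs $(\fp',\Ind_\fp^{\fp'}M)$ with $\fp'\supset\fp$ are said to lie \emph{over} $(\fp,M)$. An elementary pair is \emph{maximal} if no other elementary pair lies over it. Two pairs are identified if their subalgebras are equal and their modules are isomorphic.

\begin{theorem}\label{tmain}
\begin{itemize}
\item[(i)] Exactly one maximal elementary pair lies over any given elementary pair.
\item[(ii)] The map $(\fp,M)\mapsto\Ind_\fp^\fg M$ is a bijection from the maximal elementary pairs with $M$ irreducible onto the isomorphism classes of irreducible discrete $\fg$-modules.
\end{itemize}
\end{theorem}
\begin{proof}
Let $(\fp,M)$ be an elementary pair. We argue by induction on $\dim\fg/\fp$. After dividing $\fg$ by the kernel of $\Ind_\fp^\fg M$, we may assume that the pair is effective. Then so is every pair over it.

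If $\fg$ is elementary, the only maximal pair over $(\fp,M)$ is $(\fg,\Ind_\fp^\fg M)$. Otherwise let $\fn$ be as in Proposition \ref{pred}. By part (i) of that proposition, the subalgebra of every effective elementary pair is contained in $\fn$. So such a pair is maximal for $\fg$ if and only if it is maximal for $\fn$. Part (i) follows from the induction hypothesis for $\fn$.

Now let $(\fp,M)$ be maximal and $M$ irreducible. If $\fg$ is elementary, then $\fp=\fg$ and the induced module is $M$. Otherwise $\Ind_\fp^\fn M$ is irreducible by induction, and it is effective. By Corollary \ref{cred}, $\Ind_\fp^\fg M$ is irreducible.

Suppose that a second maximal pair induces the same $\fg$-module. It is also effective. If $\fg$ is elementary, the two pairs are clearly equal. Otherwise both lie in $\fn$, and by Corollary \ref{cred} they induce isomorphic $\fn$-modules. So they are equal by induction. This proves injectivity.

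Finally, let $V$ be an irreducible $\fg$-module. We may assume that it is faithful, and we use induction on $\dim\fg/\fc(\fg)$. If $\fg$ is elementary, take the pair $(\fg,V)$. Otherwise $V=\Ind_\fn^\fg N$ with $N$ irreducible and effective, by Corollary \ref{cred}. By Lemma \ref{lcompact}, the induction hypothesis applies to $\fn/\ker N$. So $N$ is induced from a maximal elementary pair of $\fn$. This pair is effective for $\fg$, and we saw above that it is then maximal for $\fg$.
\end{proof}

\begin{corollary}\label{cnormal}
Every irreducible discrete $\fg$-module has the form \eqref{enormal}, where $\fh$ is an open subalgebra acting through an elementary quotient, the $D_i$ are degenerate modules over the Cartan ideals of that quotient, and $M_0$ is an irreducible module over a finite-dimensional Lie algebra.
\end{corollary}
\begin{proof}
By Theorem \ref{tmain}, the module is induced from an elementary pair $(\fh,M)$ with $M$ irreducible. Choose such a pair for which $\ft=\fh/\ker M$ has the fewest Cartan ideals, say $\fs^1,\dots,\fs^l$. Then $M$ is not induced from an irreducible module over any of the subalgebras $\fn_i$. By Theorem \ref{tcartan}, $M$ is of tensor type for each $\fs^i$, and the corresponding factor $D_i$ is degenerate.

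Write $M=D_1*M'$. As a module over $\fs^i$ with $i\ge2$, $M$ is a direct sum of copies of $M'$. Hence $M'$ is of tensor type for $\fs^i$, with the same factor $D_i$. We continue with $\ft'$ and $M'$, and reach a finite-dimensional Lie algebra after $l$ steps.
\end{proof}

\begin{remark}
The topology is not essential. Let $\fg$ be any Lie algebra, and let $V$ be an irreducible $\fg$-module such that $\dim\fg v<\infty$ for one nonzero vector $v$. Then the same holds for all vectors. The subalgebras of finite codimension define a topology on $\fg$ in which the bracket is continuous, and the completion is linearly compact. Its irreducible discrete modules are exactly the modules $V$ of this kind. So Theorems \ref{tcartan} and \ref{tmain} classify them for every Lie algebra $\fg$.
\end{remark}

\subsection{Modules induced from the compact subalgebra}
Let $\fg$ be transitive, and let $R$ be an effective irreducible module over $\fc=\fc(\fg)$. Since $\fc/\ker R$ is finite dimensional, the pair $(\fc,R)$ is elementary. Let $\fp_R$ be the subalgebra of the maximal elementary pair over it, and put
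\[
\ft_R=\fp_R\big/\ker\Ind_\fc^{\fp_R}R .
\]
By Lemma \ref{lcompact}, $R$ is a module over $\fc(\ft_R)$. We call $R$ \emph{exceptional} if, for some Cartan ideal $\fs$ of $\ft_R$, it contains a finite-dimensional irreducible $\fs_0$-module $U$ that is killed by $\fs_{\ge1}$ and for which $\cV(U)$ is reducible. These $U$ are the finitely many modules mentioned in Theorem \ref{tknown}.

\begin{theorem}\label{trud}
Let $\fg$ be a transitive Lie algebra.
\begin{itemize}
\item[(i)] Every faithful irreducible $\fg$-module is a quotient of $\Ind_\fc^\fg R_1$ and a submodule of $\Ind_\fc^\fg R_2$, for some effective irreducible $\fc$-modules $R_1$ and $R_2$.
\item[(ii)] For an effective irreducible $\fc$-module $R$, the module $\Ind_\fc^\fg R$ is irreducible if and only if $R$ is not exceptional.
\item[(iii)] For such $R$, every irreducible $\fc$-submodule of $\Ind_\fc^\fg R$ lies in $\Ind_\fc^{\fp_R}R$.
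\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $V$ be faithful and irreducible. We use induction on $\dim\fg/\fc$, the case $\fg=\fc$ being trivial. We claim that there are a proper subalgebra $\fn\supset\fc$ and irreducible $\fn$-modules $N_1,N_2$ with $N_1\subset V\subset\Ind_\fn^\fg N_2$. If $\fg$ is not elementary, this is Corollary \ref{cred}.

If $\fg$ is elementary, choose a Cartan ideal and take the subalgebra \eqref{en}. It contains $\fc$ by Lemma \ref{lcelem}. When $V$ is not of tensor type, use Theorem \ref{tcartan}(i). Otherwise $V=D*M'$ with $D$ nontrivial. Take $N_1=U*M'$ for an irreducible $\fs_0$-submodule $U\subset D^{\fs_{\ge1}}$, homogeneous in types $S,H$. The module $N_2$ comes from an embedding $D\subset\cV(U')$ and Theorem \ref{tcartan}(iii). This proves the claim.

Both $N_i$ are effective, since $V$ is faithful. By Lemma \ref{lcompact} and induction, $N_1$ contains an irreducible $\fc$-module $R_1$, and $N_2\subset\Ind_\fc^\fn R_2$ with $R_2$ irreducible. The modules $R_1,R_2$ have the required properties.

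(ii) If $\Ind_\fc^{\fp_R}R$ is irreducible, then so is $\Ind_\fc^\fg R$ by Theorem \ref{tmain}. The converse is clear. So we may assume that $\fg=\ft_R$, with Cartan ideals $\fs^1,\dots,\fs^k$. Put
\[
\fg_i=\fc+\fs^1+\dots+\fs^i,\qquad M_i=\Ind_\fc^{\fg_i}R .
\]
By Lemma \ref{lcelem}, $\fg_k=\fg$, and $\fg_{i-1}$ is the subalgebra \eqref{en} for the ideal $\fs^i$ of $\fg_i$.

As a module over $\fs^i\cap\fc$, the space $M_{i-1}$ is a direct sum of copies of $R$. In type $P$, the center of $\fs^i$ is an ideal of $\fg$, so it acts bijectively on the effective module $R$. By Theorem \ref{tcartan}(i) and (iii), $M_i$ is irreducible if and only if $M_{i-1}$ is irreducible and $\fs^i$ does not make $R$ exceptional. This proves (ii).

(iii) If $\fg$ is elementary, then $\fp_R=\fg$. Otherwise, by Proposition \ref{pred}, we have $\fp_R\subset\fn$, and every irreducible $\fc$-submodule lies in $N=\Ind_\fc^\fn R$. Apply induction on $\dim\fg/\fc$ to $\fn/\ker N$, using Lemma \ref{lcompact}.
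\end{proof}

\begin{corollary}\label{cnocartan}
Let $\fg$ be transitive and have no subquotient of Cartan type; for example, let $\fg$ be solvable. Then $\Ind_\fc^\fg$ is a bijection from the effective irreducible $\fc$-modules onto the faithful irreducible $\fg$-modules.
\end{corollary}
\begin{proof}
Each $\ft_R$ is finite dimensional, so $\fp_R=\fc$ by Lemma \ref{lcompact}. Now use Theorems \ref{tmain}(ii) and \ref{trud}(i).
\end{proof}

\begin{example}
Let $X$ be an infinite-dimensional faithful irreducible module over a finite-dimensional Lie algebra $\ff$, and let $\fg=\ff\ltimes X^*$. Then $\fc=\ff[X]\ltimes X^*$, and every nonzero closed ideal contains $X^*$. So induction matches the irreducible $\fc$-modules on which $X^*$ acts nontrivially with the irreducible $\fg$-modules having the same property.
\end{example}

\begin{remark}
If $\dim R<\infty$, the dual of $\Ind_\fc^\fg R$ is the space of formal sections of a homogeneous vector bundle. Irreducible $\fc$-submodules correspond to invariant differential operators from this bundle to bundles with irreducible fiber. The subalgebra $\fp_R$ defines an invariant foliation, and Theorem \ref{trud}(iii) says that these operators differentiate only along its leaves. By Lemma \ref{lcelem}, a leaf is a product of formal discs, each acted on by an algebra of Cartan type. Thus, for these bundles, the problem of finding the invariant operators reduces to the five cases of Theorem \ref{tknown}.
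\end{remark}

\section{Classification of finite irreducible modules over Lie pseudoalgebras}\label{spseudo}

Let $H=\UU(\fd)$, where $\dim\fd<\infty$, and let $L$ be any finite Lie pseudoalgebra over $H$. We write $\cO=H^*$, which is an algebra of formal power series with commuting left and right actions of $H$.

The annihilation algebra $\cL=\cO\otimes_HL$ and the extended annihilation algebra $\fg=\fd\ltimes\cL$ are linearly compact. The $L$-modules are the discrete $\fg$-modules \cite[Propositions 9.1 and 14.2]{BDK}. Hence Section \ref{sclass} applies to all irreducible $L$-modules. For the finite ones the answer is simpler.

As in \cite{BDK3}, we require that $L$ act nontrivially on an irreducible module $V$, so that $V^\cL=0$. If $V$ is also finite, then $V^\fa$ is finite dimensional for every open subspace $\fa\subset\cL$ \cite[Lemma 14.4]{BDK}. We will also use the following remark. The $\fd$-module $\cL$ is a quotient of a finite sum of copies of $\cO$. So $\cL^*$ embeds in a free $H$-module, and
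\begin{equation}\label{etf}
\text{no nonzero element of $\fd$ has a nonzero locally finite vector in $\cL^*$.}
\end{equation}

\subsection{Tensor modules}
The annihilation algebra of $W(\fd)=H\otimes\fd$ is $\cO\otimes\fd\simeq\Der\cO$ \cite[Proposition 3.1]{BDK1}. So a homomorphism $\rho\colon L\to W(\fd)$, possibly zero, gives an action of $\fg$ on $\cO$ by derivations which extends the left action of $\fd$. Let $\fn_\rho\subset\fg$ be the stabilizer of the maximal ideal of $\cO$.

\begin{lemma}\label{lrho}
The map $\rho\mapsto\fn_\rho$ is a bijection from the homomorphisms $L\to W(\fd)$ onto the open subalgebras $\fn$ such that $\fg=\fd\oplus\fn$.
\end{lemma}
\begin{proof}
Evaluation at the origin maps $\fd$ isomorphically onto the tangent space, so $\fg=\fd\oplus\fn_\rho$. Write $\rho(a)=\sum_ih_i\otimes\partial_i$ in a basis of $\fd$. The subalgebra $\fn_\rho$ determines the value at the origin of each vector field $\sum_ixh_i\otimes\partial_i$, $x\in\cO$. So it determines the $h_i$.

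Conversely, let $\fg=\fd\oplus\fn$. The discrete module $\UU(\fg)/\UU(\fg)\fn$ is isomorphic to $H$ as a coalgebra and as a left $H$-module, and $\fg$ acts on it by coderivations. Dually, $\fg$ acts on $\cO$ by derivations, and $\fn$ is the stabilizer of the maximal ideal. We obtain a continuous homomorphism $\varphi\colon\cL\to\cO\otimes\fd$ that commutes with $\fd$.

Every continuous endomorphism of the left $H$-module $\cO$ is the right action of a unique element of $H$. Hence for $a\in L$ there are unique $h_i\in H$ with $\varphi(x\otimes_Ha)=\sum_ixh_i\otimes\partial_i$ for all $x$. The map $\rho(a)=\sum_ih_i\otimes\partial_i$ is $H$-linear and induces $\varphi$. It preserves pseudobrackets, because $\varphi$ preserves brackets and an element $\sum f_j\otimes g_j$ of $H\otimes H$ is determined by the map $(x,y)\mapsto\sum(xf_j)(yg_j)$.
\end{proof}

\begin{definition}
For a finite-dimensional irreducible $\fn_\rho$-module $R$, the \emph{tensor module} $\cV_\rho(R)$ is $\Ind_{\fn_\rho}^\fg R\simeq H\otimes R$.
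\end{definition}

When $\rho$ is the embedding of a primitive pseudoalgebra in $W(\fd)$, these are the tensor modules of \cite{BDK1,BDK2,BDK3}.

\subsection{The classification}

\begin{theorem}\label{tpseudo}
Let $L$ be a finite Lie pseudoalgebra over $\UU(\fd)$.
\begin{itemize}
\item[(i)] Every finite irreducible $L$-module is a quotient of a tensor module $\cV_\rho(R)$, and it determines the homomorphism $\rho\colon L\to W(\fd)$.
\item[(ii)] If $\ker\rho$ acts nontrivially on $\cV_\rho(R)$, then $\cV_\rho(R)$ is irreducible, and it determines $R$ up to isomorphism.
\item[(iii)] Every finite irreducible $L$-module not listed in \textup{(ii)} is pulled back from a finite irreducible module over the nonzero subalgebra $\rho(L)$ of $W(\fd)$.
\end{itemize}
\end{theorem}

All nonzero subalgebras of $W(\fd)$ are simple \cite{BDK}, so the modules in (iii) are those classified in \cite{BDK1,BDK2,BDK3,D}.

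\begin{proof}
(i) Let $V$ be finite and irreducible, and let $\fn\subset\fg$ be the preimage of $\fc(\fg/\ker V)$. By Theorem \ref{trud}(i), $V$ contains an irreducible $\fn$-module $R$ and embeds in some $\Ind_\fn^\fg R'$. The module $R$ is killed by an open subspace, so it is finite dimensional. We show that $\fg=\fd\oplus\fn$.

The dual of the image of $\cL$ in $\fg/\ker V$ is a nonzero submodule of $\cL^*$ on which $\fn$ acts locally finitely. By \eqref{etf}, $\fd\cap\fn=0$.

Fix $0\ne v\in V$ and a finite-dimensional subspace $V_0\ni v$ with $V=HV_0$. Choose $m\ge1$ such that $\cL V_0\subset\UU_m(\fd)V_0$. Since $[\fd,\cL]\subset\cL$, we get $\UU_j(\fg)V_0\subset\UU_{mj}(\fd)V_0$. Therefore
\[
\dim\UU_j(\fg)v=O(j^{\dim\fd}).
\]
On the other hand, let $y_1,\dots,y_r$ be a basis of a complement to $\fn$. The vectors $y^\alpha v$ have linearly independent leading terms in $\Ind_\fn^\fg R'$, so $\dim\UU_j(\fg)v\ge\binom{j+r}{r}$. Thus $r\le\dim\fd$, and $\fg=\fd\oplus\fn$. By Lemma \ref{lrho}, $\fn=\fn_\rho$ for some $\rho$, and $V$ is a quotient of $\cV_\rho(R)$.

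Suppose that $V$ is also a quotient of $\cV_{\rho_1}(R_1)$. The annihilator of $R_1\subset V$ in $\fg/\ker V$ is open, is $\fn_{\rho_1}$-stable, and contains no nonzero ideal. By Lemma \ref{lfil}, $\fn_{\rho_1}$ acts locally finitely on $(\fg/\ker V)^*$, that is, $\fn_{\rho_1}\subset\fn$. Both are complements to $\fd$, so they are equal, and $\rho_1=\rho$.

(ii) Let $\cK\subset\cL$ be the image of the annihilation algebra of the finite pseudoalgebra $\ker\rho$. It is a closed ideal of $\fg$ contained in $\fn_\rho$, and $\cK R\ne0$ by assumption. By Theorem \ref{tmain}, it is enough to show that the elementary pair $(\fn_\rho,R)$ is maximal.

Suppose that $(\fp,M)$ is an elementary pair over it with $\fp\ne\fn_\rho$. By Lemma \ref{lfil}, $M$ is a union of finite-dimensional $\cK$-submodules. A Lie algebra of Cartan type acts trivially on every finite-dimensional discrete module. So the image of $\cK$ in $\fp/\ker M$ contains no Cartan ideal, and it is finite dimensional by Lemma \ref{lelem}. Its dual is then a nonzero finite-dimensional subspace of $\cK^*$, stable under $\fp\cap\fd\ne0$. This contradicts \eqref{etf} for the pseudoalgebra $\ker\rho$.

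(iii) By (i) and (ii), such a module is a quotient of a tensor module on which $\ker\rho$ acts trivially. So it is a module over $\rho(L)$, and $\rho(L)\ne0$ because $L$ acts nontrivially.
\end{proof}

\end{document}
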